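\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Or}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathbf G}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\rb}{\overline r}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
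\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Integral modularity lifting theorems]{Integral modularity lifting theorems of unitary type\\ without the Taylor--Wiles hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\ell>n+1$ we prove an integral $R=\T$ theorem for definite unitary groups in $n$ variables, in Fontaine--Laffaille weight, assuming nothing about the residual image beyond irreducibility. In particular, the residual representation may become reducible over $F(\zeta_\ell)$. Apart from one case at non-minimal level, we also show that the corresponding module of automorphic forms is free of rank one.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section*{Introduction}

Our aim is to make the main theorem of Guerberoff's paper \cite{Gu} integral, and at the same time to remove its hypotheses on the size of the residual image. Let $F$ be a CM field and $\rb$ an irreducible, automorphic, conjugate self-dual mod $\ell$ representation of $\Gal(\overline F/F)$ of dimension $n<\ell$. Building on \cite{CHT,Ta}, Guerberoff identifies the reduced quotient of a Fontaine--Laffaille deformation ring of $\rb$ with a Hecke algebra \cite[Theorem 3.4]{Gu}, and deduces a modularity lifting theorem \cite[Theorem 4.1]{Gu}. The latter assumes that the image of $\rb$ over $F(\zeta_\ell)$ is big and that $\zeta_\ell\notin\overline F^{\ker\ad\rb}$.

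Thorne \cite{Th1} weakened bigness to adequacy, and the condition at $\ell$ has been relaxed in \cite{BLGGT,BLL}. These results keep the Taylor--Wiles hypothesis, that $\rb$ is irreducible over $F(\zeta_\ell)$. Without it there are lifting theorems in dimension two \cite{SW,Th2,Pa,DT} and for certain ordinary representations \cite{ANT}, whose conclusions concern points of characteristic zero. For unitary groups, the integral structure is described in \cite{CHT} under bigness, at minimal level by the method of \cite{Di}, and at other levels conditionally on Ihara's lemma (see \cite{Ya} for recent progress on that conjecture). We know of no integral $R=\T$ theorem or freeness theorem for unitary groups when an irreducible $\rb$ becomes reducible over $F(\zeta_\ell)$. That case, of which Ramanujan's $\Delta$ modulo $23$ is the simplest example, is the main concern of this paper.

Section 1 is local. Its key observation is that a crystalline representation cannot be induced from an extension ramified at $\ell$, and we make this quantitative modulo $\ell$. We also compare the deformation rings at places $q\equiv1\bmod\ell$ with the scheme of commuting matrices; a comparison in the opposite direction is used in \cite{SY}. Section 2 collects what we need about automorphic forms.

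In Section 3 we study the patched deformation space. The dual Selmer group cannot be killed, so this space is not smooth over the local deformation rings. We choose Taylor--Wiles primes in several stages so that its singularities have large codimension. Patching twice is an idea of Dotto and Thorne \cite{DT}, working at one-dimensional primes goes back to Skinner and Wiles, and the use of ultrafilters is due to Scholze \cite{Sc}.

In Section 4 we combine this with Taylor's Ihara avoidance, with the self-duality of the patched module (exploited by Manning in \cite{Ma}), and with Grothendieck's purity theorem. Section 5 draws the consequences for modularity lifting. The main result is the following; the notation is explained in Section 0.

\begin{thm*}
Let $F/F^+$ be a CM extension unramified at all finite places. Let $n\geq2$, and let $\ell>n+1$ be a prime, unramified in $F$, whose places in $F^+$ split in $F$. Let $\m$ be a non-Eisenstein maximal ideal in Fontaine--Laffaille weight, with residual representation $\rb$. Let $S_r$ be a finite set of split places $v$ with $q_v\equiv1\bmod\ell$ at which $\rb$ is trivial. Let $R$ classify the deformations of $\rb$ which are Fontaine--Laffaille above $\ell$, arbitrary at $S_r$ and unramified elsewhere. Let $W$ be the module of automorphic forms at $\m$ of Whittaker level at $S_r$, and $\T$ its Hecke algebra.
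\begin{enumerate}[(i)]
\item The map $R\to\T$ is an isomorphism of finite flat complete intersections.
\item If $S_r=\emptyset$, or if $\rb(\Gal(\overline F/F(\zeta_\ell)))$ is not abelian, then $W$ is free of rank one over $\T$.
\end{enumerate}
The same holds for $\ell=n+1$, with an auxiliary place in the level, if $\zeta_\ell\notin\overline F^{\ker\ad\rb}$.
\end{thm*}

The conditions on $F$, on the weight and on $S_r$ are those of \cite[Theorem 3.4]{Gu}. The ring considered there is a quotient of $R$. We show in Corollary \ref{nil} that it is in general not reduced, so the change of local condition at $S_r$ is necessary. We do not prove (ii) when $S_r\neq\emptyset$ and the image over $F(\zeta_\ell)$ is abelian, and we do not remove the extra hypothesis when $\ell=n+1$. The classification of finite simple groups enters through \cite{GHT}.

\section{Some notation and definitions}

\subsection{The setting}
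We follow the conventions of \cite{Gu}. The extension $F/F^+$ is unramified at all finite places, so $[F^+:\Q]\geq2$. The group $G$ is a totally definite unitary group in $n\geq2$ variables, quasi-split at all finite places. The prime $\ell>n$ is unramified in $F$. We fix a finite set $T=S_\ell\sqcup S_a\sqcup S_r$ of places of $F^+$ split in $F$, where $S_\ell$ consists of the places above $\ell$. For $v\in T$ we choose $\tilde v|v$, with decomposition group $\Gamma_v$, and identify $G(F_v^+)$ with $\GL_n(F_{\tilde v})$. The weight $\mathbf a$ satisfies $\ell-1-n\geq a_{\tau,1}\geq\dots\geq a_{\tau,n}\geq0$ for the embeddings $\tau$ above the $\tilde v$, and $M_{\mathbf a}$ is the corresponding tensor product of Weyl modules.

The coefficient field $K/\Q_\ell$ has ring of integers $\Or$, uniformizer $\lambda$ and sufficiently large residue field $k$. The theorem is insensitive to changing $K$. We take $K$ unramified if $S_r=\emptyset$, and $\zeta_\ell\in K$ otherwise.

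Let $U=\prod U_v$, with $U_v$ hyperspecial for $v\notin S_a\cup S_r$. For $v\in S_a\cup S_r$, let $U_v$ consist of the integral matrices with upper unipotent reduction, and put $\psi_v(u)=\psi_{0,v}(\sum u_{i,i+1})$, where $\psi_{0,v}$ is a non-trivial character of the residue field $k_v$. This is what we call Whittaker level. Let $S(A)$ be the space of automorphic forms of level $U$ with values in $M_{\mathbf a}\otimes\bigotimes\psi_v\otimes A$, as in \cite[\S2.3]{Gu}. Let $\m$ be a non-Eisenstein maximal ideal of the Hecke algebra of $S(\Or)$ at the split places outside $T$. Write $\T$ and $W$ for the localizations at $\m$ of this algebra and of $S(\Or)$.

Let $\rb:\Gamma_{F^+}\to\mathcal G_n(k)$ be attached to $\m$, and put $\g=\ad\rb$. The multiplier is $\epsilon^{1-n}\delta_{F/F^+}^n$ by \cite{BC}. We assume:
\begin{enumerate}
\item[(H1)] if $v\in S_r$, then $q_v\equiv1\bmod\ell$ and $\rb|_{\Gamma_v}$ is trivial;
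\item[(H2)] if $v\in S_a$, then $\rb|_{\Gamma_v}$ is unramified and $H^0(\Gamma_v,\g(1))=0$;
\item[(H3)] either $\ell>n+1$, or $S_a\neq\emptyset$ and $\zeta_\ell\notin\overline F^{\ker\ad\rb}$.
\end{enumerate}
The groups $G(F^+)\cap gUg^{-1}$ then have order prime to $\ell$, whatever the level outside $S_a$. Indeed, for $\ell>n+1$ the group $\GL_n(F)$ has no element of order $\ell$.

Let $R$ be the universal ring for deformations of $\rb$ with the above multiplier which are unramified outside $T$ and Fontaine--Laffaille at $S_\ell$. As in \cite[Proposition 3.2]{Gu}, there is a surjection $R\to\T$. At $v\in S_a$ all liftings are unramified. At $v\in S_\ell$ the lifting ring is a power series ring in $n^2+n_v\binom n2$ variables, where $n_v=[F_{\tilde v}:\Q_\ell]$ \cite[\S2.4]{CHT}. We write $L_v\subset H^1(\Gamma_v,\g)$ for the space of Fontaine--Laffaille classes.

\subsection{The cyclotomic decomposition}
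Since $F(\zeta_\ell)/F$ is cyclic, $\rb|_{\Gamma_{F(\zeta_\ell)}}=\bigoplus_{i\in\Z/d}V_i$, where the $V_i$ are distinct irreducible representations permuted cyclically. For $s|d$, the restriction $\rb|_{\Gamma_F}$ is induced from the subextension $F_s$ of degree $s$, which is totally ramified above $\ell$. By (H3), $F_d\neq F(\zeta_\ell)$, so $H^0(\Gamma_F,\g(1))=0$.

In a basis adapted to the $V_i$, let $\A_s\cong M_{n/s}(\Or)^s$ be the block diagonal algebra whose reduction is spanned by $\rb(\Gamma_{F_s})$. Let $\G_s$ be its normalizer in $\mathcal G_n$. Then $\rb$ takes values in $\G_s(k)$, and $\G_1=\mathcal G_n$.

The image of $\rb$ over $F(\zeta_\ell)$ is abelian exactly when $d=n$. In that case the whole image has order prime to $\ell$. We then put $\ft=\A_n\otimes k$ and
\[ \g_J=\bigoplus_{i-i'\in J}\Hom(V_i,V_{i'})\qquad\text{for }J=-J\subset\Z/n\setminus\{0\}. \]
These are $\Gamma_{F^+}$-modules. We write $\g'$ for the largest of them, so that $\g=\ft\oplus\g'$.

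\section{Local deformation rings}

\subsection{Places prime to $\ell$}
Let $q\equiv1\bmod\ell$, and let $\ell^a$ exactly divide $q-1$. Let $\X$ be the $\Or$-scheme of pairs $(\Phi,\Sigma)\in\GL_n^2$ with $\Phi\Sigma=\Sigma^q\Phi$. By a theorem of Helm, it is a reduced, flat, local complete intersection of relative dimension $n^2$ \cite[Theorem 2.5]{Sh}. Let $\mathcal N\subset\X_k$ be the open and closed locus where $\Sigma$ is unipotent. At a point of $\mathcal N$ the two matrices commute. We call the point \emph{good} if their common centralizer has dimension $n$.

Fix distinct $\ell$-th roots of unity $\zeta_1,\dots,\zeta_n$, and define functions $f_1,\dots,f_n$ and $\nu$ by
\[ \det(X-\Sigma)=\prod_i(X-\zeta_i)+\sum_jf_jX^{n-j},\qquad \nu=\det(1+\Sigma+\dots+\Sigma^{\ell^a-1}). \]

\begin{lemma}\label{away}
\begin{enumerate}[(i)]
\item The points which are not good have codimension at least $3$ in $\mathcal N$.
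\item At a good point $x$ we have $\Or_{\X,x}=B/(g_1,\dots,g_n)$, where $B$ is a local ring of a smooth $\Or$-subscheme of $\GL_n^2$, both $(g_i)$ and $(f_j)$ are regular sequences in $B$, and $(g)\subset\m_B\cdot(f)$.
\item If $x$ is a generic point of $\mathcal N$, then $\m_x\nu\subset\lambda\Or_{\X,x}$.
\item $\X_K$ is smooth along $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The locus where $N=\Sigma-1$ has a given Jordan type is open in a vector bundle over the orbit, and has dimension $n^2$. So we may fix $N$, over an algebraically closed field. A matrix $\Phi$ commuting with $N$ induces block triangular matrices $\Phi^+$ on $\operatorname{coker}N$ and $\Phi^-$ on $\ker N$, the blocks being indexed by the sizes of the Jordan blocks. These have opposite shapes, the same diagonal blocks, and otherwise independent entries.

If for each $\alpha$ one of $\Phi^\pm-\alpha$ has corank at most $1$, then each generalized eigenspace of $\Phi$, or its dual, is a cyclic module, and the point is good. For fixed $\alpha$, the locus where both coranks exceed $1$ has codimension at least $4$. Indeed, corank at least $2$ in one diagonal block has codimension $4$. Otherwise at least two diagonal blocks have corank $1$, and one further condition is imposed on each of the two triangular parts. Letting $\alpha$ vary gives (i).

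(ii) Put $\mathsf G=\Phi\Sigma-\Sigma^q\Phi$ and $\mathsf C=\Phi\Sigma-\Sigma\Phi$. Write $X^q-X=h(X)\prod(X-\zeta_i)$. Then $h(1)\in(\lambda)$, because $\ell>n$. By Cayley--Hamilton,
\[ \mathsf G-\mathsf C=\sum_jf_j\,h(\Sigma)\Sigma^{n-j}\Phi. \]
At a point where $\Sigma^{q-1}=1$, a matrix $y$ is orthogonal to the image of $d\mathsf G$ under the trace form if and only if $y\Sigma=\Sigma y$ and $y\Phi=q\Phi y$. So at $x$ the images of $d\mathsf G$ and $d\mathsf C$ both equal the orthogonal complement of the centralizer.

Over the local ring of $\GL_n^2$ at $x$, choose a basis $y_1,\dots,y_{n^2}$ of matrices whose first $n$ members lift a basis of the centralizer. Put $g_i=\tr(y_i\mathsf G)$ and $c_i=\tr(y_i\mathsf C)$. Then $g_i-c_i\in(f)$. For $i\leq n$ we even have $g_i-c_i\in\m\cdot(f)$, since $y_ih(\Sigma)\Sigma^{n-j}\Phi$ is nilpotent at $x$.

The $c_j$ with $j>n$ define a smooth scheme of relative dimension $n^2+n$. Commuting pairs with $\Phi$ regular semisimple form a smooth scheme of that relative dimension, and they are dense among all commuting pairs in every characteristic \cite{MT}. Hence $c_i\in(c_j:j>n)$ for $i\leq n$. The coefficients lie in $\m$, because $dc_i$ vanishes at $x$. So we may take $B$ to be defined by the $g_j$ with $j>n$. The two sequences are regular by a count of dimensions.

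(iii) At the generic point of a component through $x$, the eigenvalues of $\Sigma$ are $\ell$-power roots of unity. The $q$-th power map permutes them with orbits of $\ell$-power length, so fixes them. Thus $\nu$ vanishes on the component unless $\Sigma$ is unipotent on it. So $\nu$ is killed by the ideal of the reduced unipotent locus. The special fibre of that locus is generically reduced \cite[Lemma 3.2]{Ta}, which gives (iii).

(iv) Here $\Sigma$ is regular semisimple and commutes with $\Phi$, so the two conditions on $y$ in (ii) give $(q-1)y=0$.
\end{proof}

\begin{lemma}\label{koszul}
Let $f=(f_1,\dots,f_c)$ and $g=(g_1,\dots,g_c)$ be regular sequences in a regular local ring $B$, with $(g)\subset\m_B\cdot(f)$. Let $M$ be a finite module over $A=B/(g)$. Suppose that $M$ and the Koszul homology modules $H_j(f;M)$ are maximal Cohen--Macaulay or zero. Suppose also that $M$ is free at the primes of height at most $1$ containing $f$. Then $M$ is free.
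\end{lemma}

\begin{proof}
Put $\bar A=A/(f)$ and $\bar M=M/fM$. Expressions for the $g_i$ in terms of the $f_j$ give Koszul $1$-cycles $z_i$ with coefficients in $\m$, and $H_*(f;A)$ is the exterior algebra over $\bar A$ on the $z_i$. Adjoining divided power variables $Z_i$ with $dZ_i=z_i$ gives Tate's resolution of $\bar A$ over $A$ (see \cite[\S6]{Av}). It is minimal, with Poincar\'e series $(1-t)^{-c}$.

The map $H_j(f;A)\otimes\bar M\to H_j(f;M)$ is an isomorphism in codimension one between maximal Cohen--Macaulay $\bar A$-modules, hence an isomorphism. Tensor Tate's resolution with $M$ and filter by the degree in $Z$. The first page of the spectral sequence is $\Gamma(Z)\otimes\bigwedge(z)\otimes\bar M$ with $dZ_i=z_i$, which is acyclic in positive degrees. So $\operatorname{Tor}^A_{>0}(M,\bar A)=0$, and the Poincar\'e series satisfy $P^A_{\bar M}=(1-t)^{-c}P^A_M$.

Shamash's inequality \cite[\S3.3]{Av} gives $P^A_{\bar M}\leq(1-t^2)^{-c}P^B_{\bar M}$. Thus $P^A_M(t)$ is bounded for $0<t<1$, and $M$ has finite projective dimension. By Auslander--Buchsbaum it is free.
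\end{proof}

\subsection{Places above $\ell$}

\begin{lemma}\label{atl}
Let $v\in S_\ell$.
\begin{enumerate}[(i)]
\item For $s>1$, the ring of $\G_s$-valued Fontaine--Laffaille liftings of $\rb|_{\Gamma_v}$ has no points of characteristic zero, and has dimension at most $n^2/s+n_v\binom{n/s}2$.
\item If $d=n$, the projection of $L_v$ to $H^1(\Gamma_v,\g_J)$ has codimension $n_v\binom{|J|+1}2$.
\item Suppose that $d=n$. Let $w_v\in H^1(\Gamma_v,\g)$ be the difference between a Fontaine--Laffaille lifting to the Witt vectors $W_2(k)$ and the Teichm\"uller lifting. Then $w_v\notin L_v+H^1(\Gamma_v,\ft)$. Every $\G_n$-valued Fontaine--Laffaille lifting is defined over a ring killed by $\ell$, and is conjugate to an unramified twist of $\rb|_{\Gamma_v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first describe the Fontaine--Laffaille extensions of characters over an unramified field $F'/\Q_\ell$. Index its embeddings $\tau$ cyclically. For a character $\chi$ with weights $h_\tau\in[0,\ell-2]$, put
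\[ x_\tau(\chi)=\sum_{i\geq1}h_{\tau+i}\ell^{-i}\in[0,1). \]
Modulo $\Z$ this is additive in $\chi$. Restriction to the Kummer tower of $-\ell$ takes a Fontaine--Laffaille module to the \'etale $\varphi$-module whose matrices are its Frobenius matrices multiplied by the diagonal matrices with entries $u^{h_\tau}$; see \cite{Br,LLMPQ}.

Let $\chi,\chi'$ have $m_\tau=h_\tau-h'_\tau\neq0$ for all $\tau$. Extensions of their $\varphi$-modules are classified by $\mathcal D/(\varphi-1)\mathcal D$, where $\mathcal D=\bigoplus k((u))b_\tau$ and $\varphi(b_{\tau-1})\in k^\times u^{-m_\tau}b_\tau$. The Fontaine--Laffaille extensions have as a basis the $b_{\tau-1}$ with $m_\tau>0$. Give the monomial $u^jb_\tau$ the label $(\tau,x_\tau(\chi)-x_\tau(\chi')-j)$. As $\varphi$ multiplies the second entry by $\ell$, the monomials with positive label outside the image of $\varphi$ form a basis of $\mathcal D/(\varphi-1)\mathcal D$. The labelled lines depend only on $\chi'/\chi$. No $b_\tau$ lies in the image of $\varphi$, since $\ell\nmid m_\tau$. Therefore:
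\begin{equation}\label{FL}
\parbox{0.85\textwidth}{the Fontaine--Laffaille extensions map isomorphically onto the span of the lines labelled $(\tau,x_\tau(\chi)-x_\tau(\chi'))$, for those $\tau$ at which this difference is positive.}
\end{equation}
Fontaine--Laffaille self-extensions of a character are unramified.

(i) A crystalline representation is not isomorphic to its twist by a ramified character of finite order. This gives the first claim, so it remains to bound the tangent space. Write $\rb|_{\Gamma_v}=\Ind\theta$. The representations with Fontaine--Laffaille induction form an abelian category, and we need
\[ \dim\operatorname{Ext}^1(\theta,\theta)-\dim\End(\theta)\leq n_v\tbinom{n/s}2 \]
in that category. The left side is subadditive in each variable, so we may assume that $\theta$ is semisimple.

Over an unramified $F'/F_{\tilde v}$ of degree prime to $\ell$, we then have $\Ind\theta=\bigoplus_{a\leq n/s}\bigoplus_{i\in\Z/s}\chi_a\eta^i$, where $\eta$ has order $s$ and $x_\tau(\eta)\equiv1/s$. At each $\tau$ these characters have distinct weights. The module $\Ind\ad\theta$ is the sum of the characters $\chi_b\chi_a^{-1}\eta^j$, each embedded diagonally in $\bigoplus_i\Hom(\chi_a\eta^i,\chi_b\eta^{i+j})$. So a line can contribute only if it is allowed by \eqref{FL} for every $i$. Put $y_\tau(a)=\min_ix_\tau(\chi_a\eta^i)<1/s$. Taking the minimizing $i$ shows that the label must be $(\tau,y_\tau(a)-y_\tau(b))$, and this determines $j$. Hence each $\tau$ and each unordered pair $a\neq b$ give at most one line, and the remaining classes are unramified. The group $\Gal(F'/F_{\tilde v})$ permutes the $\tau$ freely, so taking invariants gives the bound.

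(ii) Over $F'$ we have $\g=\bigoplus_{m\in\Z/n}\eta^{-m}\otimes k^{\Z/n}$, and $\g_J$ is given by the Fourier modes in $J$. Let $0<m<n$. By \eqref{FL} and a count of dimensions, $H^1(F',\eta^{-m})$ is the sum of the lines $(\tau,m/n)$. For each $\tau$, the Fontaine--Laffaille classes correspond to the functions on $\Z/n$ supported on $n-m$ consecutive residues. By Vandermonde, their projection to the modes in $J$ has rank $\min(|J|,n-m)$. For $m=0$ they are the unramified classes. So each $\tau$ contributes
\[ |J|+\sum_{m=1}^{n-1}\max(0,|J|-n+m)=\tbinom{|J|+1}2 \]
to the codimension. We take invariants as before.

(iii) Over $F'$ we may compute $w_v$, modulo Fontaine--Laffaille classes, with a sum of crystalline characters of weights $h_{i,\tau}$. It lies in the summand $m=0$. On inertia, its $i$-th entry is the homomorphism $\pm\sum_\tau h_{i,\tau}\,\tau(\ell^{-1}\log)$ on the units of $F'$. This depends on $i$, since the weights are distinct modulo $\ell$. In this summand $L_v$ is unramified and $\ft$ consists of the scalars, which proves the first assertion.

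In particular there is no $\G_n$-valued Fontaine--Laffaille lifting to $W_2(k)$. By the proof of (i), the only tangent directions are conjugation and unramified twisting. After removing these, the lifting ring over the Witt vectors is a quotient of $W(k)$, hence equals $k$.
\end{proof}

\section{Automorphic forms on unitary groups}

Let $\Delta$ be the largest $\ell$-group quotient of $\prod_{v\in S_r}(k_v^\times)^n$. Define $P$ as we defined $W$, but take the level at $S_r$ to be the kernel of the map from the product of the Iwahori subgroups to $\Delta$. We write $\sigma_v$ for a generator of tame inertia at $v$.

\begin{prop}\label{forms}
\begin{enumerate}[(i)]
\item $P$ is free over $\Or[\Delta]$. For $v\in S_r$, the characteristic polynomial of $\sigma_v$ acts on $P$ as $\prod_i(X-d_{v,i})$, where the $d_{v,i}$ generate the cyclic factors of $\Delta$.
\item $W$ is isomorphic to the summand of $P$ cut out by an idempotent of the Hecke algebra at $S_r$.
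\item $W[1/\ell]$ is free of rank one over $\T[1/\ell]$, and generates $P[1/\ell]$ under the Hecke operators at $S_r$.
\item $W$ has a perfect $\Or$-bilinear pairing for which $\T$ is self-adjoint.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi$ be an automorphic representation belonging to $\m$. Its base change is cuspidal, so $\pi$ is generic at split places. It is determined by its Hecke eigenvalues and has multiplicity one, by Labesse's theorem \cite[Theorem 2.2 and Remark 2.5]{Gu}.

For $v\in S_r$ the eigenvalues of $\sigma_v$ are $\ell^a$-th roots of unity, as in Lemma \ref{away}(iii). By local-global compatibility, $\pi_{S_r}$ is a subquotient of a tame principal series whose inducing character restricts to a character $\theta$ of $\Delta$. The characters of $\Delta$ on the corresponding part of $P$ are permutations of $\theta$, which gives the formula in (i). Freeness holds because the arithmetic stabilizers have order prime to $\ell$.

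Let $H=\prod_{v\in S_r}\GL_n(k_v)$, with Borel subgroup $B$. As $\ell\nmid[H:B]$, the Steinberg representation is irreducible modulo $\ell$. Its projective cover is a summand of the Gelfand--Graev module, and also of the permutation module on $H/\ker(B\to\Delta)$. It maps non-trivially to every $\Ind_B^H\theta$, whereas the whole Gelfand--Graev module has only a line of such maps. So the complementary summand contributes nothing to $W$, and (ii) follows.

At $v\in S_a\cup S_r$, the generic representation $\pi_v$ is induced from tame twists of Steinberg representations. By heredity of Whittaker models for $\GL_n(k_v)$, it has exactly one line of $(U_v,\psi_v^{-1})$-eigenvectors. This gives (iii), since $\pi$ contributes a simple Hecke module to $P$.

For (iv), diagonalize the hermitian form. Conjugation of matrix entries is then an automorphism $\vartheta$ of $G$ over $F^+$. At split places it is $g\mapsto{}^tg^{-1}$ up to an inner automorphism. At inert places it preserves the isometry class of a modular lattice, hence the conjugacy class of $U_v$. So there is an adelic element $\gamma$ such that $\vartheta'=\gamma^{-1}\vartheta(\cdot)\gamma$ preserves $U$ and equals $g\mapsto J_v\,{}^tg^{-1}J_v^{-1}$ at split places. Here $J_v$ is the antidiagonal permutation matrix for $v\in S_a\cup S_r$, and $J_v=1$ otherwise.

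The automorphism $\vartheta'$ inverts the $\psi_v$. It takes $M_{\mathbf a}$ to its dual, because Weyl modules in the lowest alcove are irreducible modulo $\ell$. Hence
\[ \langle f,f'\rangle=\sum_x\#\big(G(F^+)\cap xUx^{-1}\big)^{-1}\big(f(x),f'(\vartheta(x)\gamma)\big), \]
summed over the double cosets, is a perfect pairing. The adjoint of $[UgU]$ is $[U\vartheta'(g)^{-1}U]$, and $\vartheta'(g)^{-1}=g$ if $g$ is diagonal at a split place outside $T$.
\end{proof}

A \emph{Taylor--Wiles place of level $N$} is a split place $v\notin T$ with $q_v\equiv1\bmod\ell^N$ and $\rb(\Frob_{\tilde v})$ semisimple, together with an eigenvalue $\alpha$. Its \emph{type} is the pair $(\rb(\Frob_{\tilde v}),\alpha)$. For a lifting $\rho$, let $e_v$ be the idempotent polynomial in $\rho(\Frob_{\tilde v})$ which lifts the projection to the $\alpha$-eigenspace. Thorne's local condition at $v$ is
\begin{equation}\label{TW}
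\rho(\sigma_v)=1+(t_v-1)e_v\quad\text{for a scalar }t_v.
\end{equation}

Let $Q_N$ be a finite set of such places, and $\Delta_N$ the largest $\ell$-group quotient of $\prod_{v\in Q_N}k_v^\times$. We use the following from \cite[Propositions 5.9 and 5.12, and the proof of Theorem 6.8]{Th1}, where adequacy serves only to choose the places. In the forms of a suitable level at $Q_N$, normal in a parahoric subgroup with two blocks, there are direct summands $P_N$ and $W_N$. They are free over $\Or[\Delta_N]$, with coinvariants $P$ and $W$. The deformation ring with condition \eqref{TW} at $Q_N$ acts on them, the $t_v$ acting as generators of $\Delta_N$. The summands are cut out by polynomials, with coefficients in the global Hecke algebra, in double cosets of diagonal matrices at $Q_N$.

Parts (i), (ii) and (iv) above hold for $P_N$ and $W_N$, and $P_N$ is free over $\Or[\Delta\times\Delta_N]$. For (iv), take $J_v$ at $v\in Q_N$ to be $1$ on the first block and a uniformizer on the second. Then $\vartheta'$ preserves the level, and the double cosets just mentioned are self-adjoint.

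\section{Patched deformation spaces}

\subsection{The residual image}
We use two facts about irreducible finite subgroups of $\GL_m(\overline k)$ from \cite[Theorem 1.2 and \S2]{GHT}. If $m<\ell$, the semisimple elements span the matrix algebra. If $m<\ell-1$, there is no composition factor of order $\ell$.

\begin{lemma}\label{lie}
The semisimple elements of $\rb(\Gamma_{F(\zeta_\ell)})$ generate $\bigoplus_i\End V_i$ as a Lie algebra.
\end{lemma}

\begin{proof}
Let $m=n/d$. These elements span each $\End V_i$, and the traces of the $V_i$ are linearly independent on them. So we may assume $m,d\geq2$, whence $\ell>2m$. By Goursat's lemma it suffices to exclude that the image in some $\mathfrak{pgl}(V_i)\oplus\mathfrak{pgl}(V_j)$ is the graph of an isomorphism. Such an isomorphism comes from an identification $V_j=V_i\otimes\eta$ or $V_j=V_i^\vee\otimes\eta$, for a character $\eta$.

In the first case, $\eta(g)g-g$ is scalar on $V_i$ for every semisimple $g$. So $\eta(g)=1$ if $g$ is not scalar on $V_i$. Multiplying by such an element gives the same when $g$ is scalar on $V_i$. Hence $\eta=1$, a contradiction.

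In the second case, $g+\eta(g)g^{-1}$ is scalar on $V_i$. So $g$ has eigenvalues $\alpha$ and $\eta(g)/\alpha$ on $V=V_i\oplus V_j$, each $m$ times. Comparing Brauer characters gives
\[ (m+1)[\wedge^2V]-(m-1)[\operatorname{Sym}^2V]=2m^2[\eta]. \]
But $V\otimes V$ is semisimple by \cite{Se}, so $\eta$ occurs exactly once in each of $\wedge^2V$ and $\operatorname{Sym}^2V$. Thus $m=1$, a contradiction.
\end{proof}

\subsection{Systems of Taylor--Wiles places}
Fix a non-principal ultrafilter on the positive integers. A \emph{system} $Q$ is a finite set of sequences $v=(v_N)$, where $v_N$ is a Taylor--Wiles place of level $N$ and of type independent of $N$. The places are required to be distinct for each $N$.

We consider two kinds of deformation problem, each with a coefficient algebra $\A$.
\begin{enumerate}
\item[(A)] $\A=\A_s$, and the deformations of $\rb$ take values in $\G_s$.
\item[(B)] $d=n$, and $\A=\ft\oplus\g_J(1)$ is a square-zero extension of $\ft$. The deformations are the $(1+\beta)\rho_0$ over $k$-algebras, where $\rho_0$ is $\G_n$-valued and $\beta$ is a residually zero cocycle with values in the part $\g_J(1)$ of $\ad\rho_0(1)$.
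\end{enumerate}
Deformations are taken up to conjugation by residually trivial units of $\A$. The conditions at $T$ are given by a conjugation-invariant quotient $\Lambda$ of the completed tensor product of the local lifting rings. We impose \eqref{TW} at $Q_N$, and allow no other ramification.

Let $R_Q$ be the inverse limit over $a$ of the ultraproducts of the rings $R_{Q_N}/\m^a$. It is a complete Noetherian local ring, and we put $X_Q=\Spec R_Q$. Framing at $T$ gives a power series ring $R_Q^\square$ over $R_Q$ in $|T|\rk\A$ variables. Galois elements, and representations and cocycles with finite coefficients, will mean sequences of such objects modulo the ultrafilter. With profinite coefficients they mean compatible systems. Put
\[ \gamma_Q=|Q|-\sum_{v|\infty}\dim(\A\otimes k)^{c_v},\qquad \chi=\dim\Lambda-|T|\rk\A-\sum_{v|\infty}\dim(\A\otimes k)^{c_v}. \]

Let $\Omega_Q$ be the module of continuous differentials of $R_Q^\square$ over $\Lambda$, restricted to $X_Q$ by setting the framing variables to zero. Call $x\in X_Q$ \emph{smooth} if the fibre of $\Omega_Q$ at $x$ has dimension at most $\gamma_Q$. This is an open condition. By the Jacobian criterion,
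\begin{equation}\label{expected}
\dim Y\leq|Q|+\chi\quad\text{if $Y\subset X_Q$ is closed, irreducible and contains a smooth point.}
\end{equation}

If $Q\subset Q'$, then $X_Q$ is cut out of $X_{Q'}$ by the equations $t_v=1$ for $v\in Q'\setminus Q$. So smooth points remain smooth, and for closed $Y\subset X_{Q'}$ we have
\begin{equation}\label{cut}
\dim Y-|Q'|\leq\dim(Y\cap X_Q)-|Q|.
\end{equation}
We say that a statement holds \emph{for large $Q$} if every system lies in one from which point on it holds.

Call $x$ \emph{degenerate} if, for some type, all the $t_v$ of that type are roots of unity at $x$. Every pair consisting of a semisimple element of $\rb(\Gamma_{F(\zeta_\ell)})$ and an eigenvalue is a type, by Chebotarev. If $Q$ has $C$ members of each type, an irreducible closed set with degenerate generic point has dimension at most $|Q|-C+\dim X_\emptyset+1$. Such sets can therefore be ignored when proving a bound $|Q|+b$ for large $Q$.

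In case (A), let $X^{(s')}_Q$ be the closed locus of deformations conjugate into $\G_{s'}$. Call $x$ \emph{special} if it is degenerate, or lies in $X_Q^{(s')}$ for a proper multiple $s'|d$ of $s$. In case (B), call $x$ special if it is degenerate, or comes from the problem for a proper subset of $J$.

\begin{prop}\label{cheb}
Every system $Q$ lies in a system $Q'$ such that all non-special points of $X_Q$ are smooth in $X_{Q'}$. In case (B) with $J=\emptyset$, we can arrange that all points of $X_{Q'}$ are smooth.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $Q'$.} For an $R_Q$-module $E$ of finite length, let $\mathsf D_Q(E)$ be the dual Selmer group of $\A\otimes E$, with no condition at $T$. At $v\in Q$, the part of $\A\otimes E$ commuting with $e_v$ is unramified, and its complement has no cohomology. The tangent space to \eqref{TW} consists of the unramified classes and a copy of $e_v\otimes E$. So the dual condition on a class $\xi$ is that it is trivial on inertia and that $\xi(\Frob_{\tilde v})$ kills $e_v\otimes E$. Since $H^0((\A\otimes k)^\vee(1))=0$, the Greenberg--Wiles formula gives
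\begin{equation}\label{GW}
\len\Hom(\Omega_Q,E)=\gamma_Q\len E+\len\mathsf D_Q(E).
\end{equation}

Let $\Gamma_\infty=\Gamma_{F(\zeta_{\ell^\infty})}$. For $g\in\Gamma_\infty$ with $\rb(g)$ semisimple and $\alpha$ an eigenvalue, define $e_{g,\alpha}$ as we defined $e_v$. Consider the conditions
\begin{equation}\label{kill}
\xi(g)\text{ kills }e_{g,\alpha}\otimes E.
\end{equation}
The $R_Q$-module $\varinjlim_a\mathsf D_Q(R_Q/\m^a)$ is Artinian, because its $\m$-torsion embeds in a residual $H^1$ of finite dimension. So on this module finitely many of the conditions \eqref{kill} imply all the others.

Represent each of these finitely many by a sequence $(g_N,\alpha)$. By Chebotarev, choose $v_N$ whose Frobenius agrees with $g_N$ on $\zeta_{\ell^N}$, on the universal deformation modulo $\m^N$, and on its dual Selmer cocycles. Adjoin these sequences to $Q$ to form $Q'$. Every $E$ is a quotient of a power of some $R_Q/\m^a$. Hence, for every $E$, each class in $\mathsf D_{Q'}(E)$ satisfies all the conditions \eqref{kill}.

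\emph{Step 2: the idempotents span.} By countable prime avoidance in complete local rings, a non-special point specializes to a non-special point $x$ of dimension one. So we need only treat such an $x$. Let $\Or_x$ be the normalization of its ring, with uniformizer $\varpi$ and fraction field $K_x$, and let $\rho$ be the deformation at $x$.

Let $\h\subset\A\otimes K_x$ be the span of the Galois conjugates of those $e_v$ for which $t_v$ is not a root of unity. It is stable under conjugation by $\rho(\sigma_v)$, which has the same eigenspaces as $\ad e_v$. So $\h$ is a Lie algebra. We claim that $\h=\A\otimes K_x$.

By Lemma \ref{lie}, the reduction of the lattice $\h\cap(\A\otimes\Or_x)$ contains $\bigoplus\End V_i$. As $\ell>n$, this lattice contains an element whose reduction is diagonal with distinct entries. After a residually trivial conjugation the element is itself diagonal. The projection onto the diagonal is an integral polynomial in its adjoint action. So $\h$ contains all diagonal matrices, by Nakayama's lemma, and is spanned by them and by root lines.

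In case (A) it follows that $\h$ is an associative algebra. Its radical is zero, because $\rho|_{\Gamma_F}$ is irreducible. Its primitive central idempotents are diagonal and are permuted transitively by $\Gamma_F$, and their reductions commute with $\bigoplus\End V_i$. Hence $\h=\A_{s'}\otimes K_x$ for some $s'$, and $\rho$ takes values in $\G_{s'}$. In case (B), Galois stability shows that $\h$ comes from $\ft\oplus\g_{J'}(1)$ for some $J'\subset J$, and that $\beta$ takes values in $\h$. In both cases the claim follows, since $x$ is not special. Each $e_v$ equals $e_{g,\alpha}$ for $g$ the prime-to-$\ell$ part of Frobenius, so the $e_{g,\alpha}$ span $\A\otimes K_x$.

By \eqref{GW}, it remains to show that the groups $\mathsf D_{Q'}(\Or_x/\varpi^a)$ are bounded as $a$ varies. Their numbers of generators are bounded.

\emph{Step 3: case (B).} Choose $b$ such that the $e_{g,\alpha}$ span a lattice containing $\varpi^b\A$. Let $\xi\in\mathsf D_{Q'}(\Or_x/\varpi^a)$, and let $\Pi$ be the image of $(\rho\bmod\varpi^a)\times\epsilon$. For $\gamma$ in the kernel, comparing \eqref{kill} for $g$ and $\gamma g$ gives $\varpi^b\xi(\gamma)=0$. So $\varpi^b\xi$ is inflated from $\Pi$.

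The group $\Pi$ has a normal Sylow $\ell$-subgroup, whose composition factors as a Galois module are trivial or occur in $\ft$ or $\g_J(1)$. Those of the coefficient module occur in $\ft(1)$ or $\g_J$. These two lists are disjoint. Indeed, $\Gamma_{F(\zeta_\ell)}$ acts trivially on $\ft$ and without invariants on $\g_J$. Also, an inertia group of $F_n$ above $\ell$ acts by scalars on $\rb$ and non-trivially on $\zeta_\ell$. So $H^1(\Pi,-)$ vanishes on the coefficient module, and $\varpi^b\xi=0$.

If $J=\emptyset$, the same argument applies to $E=k$, since the $e_{g,\alpha}$ span $\ft$. The closed point is then smooth.

\emph{Step 4: case (A).} Identify $\A$ with its dual by the trace form. If the groups are unbounded, we obtain a non-torsion class $\xi$ with values in $\A\otimes\Or_x(1)$ satisfying \eqref{kill}. Put $\rho'=(1+\varepsilon\xi)\rho$, where $\varepsilon^2=0$. This is a representation of $\Gamma_\infty$, and it makes $\A\otimes K_x[\varepsilon]$ into an extension of $\Gamma_{F^+}$-modules of $\A\otimes K_x$ by $\A\otimes K_x(1)$. Let $e'_{g,\alpha}$ be the idempotents for $\rho'$. As $\xi$ is trivial on inertia at $v\in Q$, we have $\rho'(\sigma_v)=1+(t_v-1)e'_v$ for an idempotent $e'_v$.

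Condition \eqref{kill} says that the determinant $\delta(g)$ of $\rho'(g)$ on the image of $e'_{g,\alpha}$ lies in $K_x$. Suppose that $t_v$ is not a root of unity. Then $z=t_v^{\ell^j}-1$ is non-zero and tends to $0$ as $j\to\infty$, and
\[ \delta(\sigma_v^{\ell^j}g)/\delta(g)=1+z\tr(e'_ve'_{g,\alpha})+O(z^2). \]
So $\tr(e'_ve'_{g,\alpha})\in K_x$, and likewise for the Galois conjugates of $e_v'$.

The $\varepsilon$-coefficient of the trace form is non-degenerate. For this form, the $K_x$-span of these conjugates is thus orthogonal to the span of the $e'_{g,\alpha}$. Both spans surject onto $\A\otimes K_x$ by Step 2, so both map isomorphically. The extension therefore splits, which means that the class $\ad\xi$ with values in $\End(\A\otimes K_x)(1)$ is zero. The Killing form of $\mathfrak{sl}_{n/s}$ is non-degenerate. So, after scaling, we may take $\xi$ to have values in the centre $\mathfrak z$ of $\A\otimes\Or_x$, twisted by $\epsilon$.

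Now $\xi|_{\Gamma_\infty}$ is a homomorphism. Let $\gamma\in\Gamma_\infty\cap\ker\rb$, and apply \eqref{kill} to $g$ and $\gamma g$. The ranks of $e_{\gamma g,\alpha}$ on the $s$ blocks do not depend on $\gamma$, and these vectors of ranks span $k^s$. So $\xi(\gamma)=0$. If $\ell>n+1$, then $\rb(\Gamma_\infty)$ has no quotient of order $\ell$, and $\xi$ is inflated from $\Gal(F(\zeta_{\ell^\infty})/F^+)$. It vanishes because $F_d\neq F(\zeta_\ell)$. Otherwise (H3) provides a central element of $(\rb\times\epsilon)(\Gamma_F)$ acting on $\mathfrak z(1)$ by a scalar $\not\equiv1$, and again $\xi=0$. This contradiction finishes the proof.
\end{proof}

\subsection{The singularities of the patched space}
We return to the deformation problem of $R$, for which $\chi=1$. Let $\Lambda_r$ be the completed local ring of $\X_r=\prod_{v\in S_r}\X_v$ at $\rb$, so that $\Lambda$ is a power series ring over $\Lambda_r$. Condition \eqref{TW} is formally smooth in the limit, since $t_v^{q_v}=t_v$ is automatic over a given Artinian ring when $N$ is large. So the obstruction theory of \cite[Corollary 2.2.12 and Lemma 2.3.4]{CHT} gives a presentation
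\begin{equation}\label{pres}
R_Q^\square=\Lambda_r[[y_1,\dots,y_g]]/(p_1,\dots,p_h),\qquad \dim\Lambda_r+g-h=D:=1+|Q|+n^2|T|.
\end{equation}
Let $Z\subset\Spec R_Q^\square$ be the locus where $(\partial p_i/\partial y_j)$ has rank less than $h$. Outside $Z$ the morphism to $\X_r$ is regular, that is, flat with geometrically regular fibres. Let $\mathcal W$ be the special fibre of the closure of the singular locus of $\X_{r,K}$. We use the same letter for its preimages.

\begin{prop}\label{sing}
For large $Q$ the following hold.
\begin{enumerate}[(i)]
\item $\dim Z\leq D-2$.
\item If $d<n$, then $\dim Z\leq D-3$ and $\dim(Z\cap\mathcal W)\leq D-4$.
\item If $S_r=\emptyset$, then $R_Q^\square$ is regular outside a closed set of dimension at most $D-3$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to bound the intersections with $X_Q$, with $D$ replaced by $|Q|+1$.

\emph{Step 1: an induction.} Let $Z_Q\subset X_Q$ be closed sets of non-smooth points with $Z_{Q'}\cap X_Q\subset Z_Q$. For an integer $b$, consider the statement
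\[ (*_s)\qquad\dim(Z_Q\cap X_Q^{(s)})\leq|Q|+b\quad\text{for large }Q. \]
Let $\chi_s$ be the invariant $\chi$ of problem (A) for $\G_s$. Suppose that $(*_{s'})$ holds for all proper multiples $s'$ of $s$, and that $s=1$ or $\chi_s\leq b$. Then $(*_s)$ holds.

Indeed, take $Q$ large and apply Proposition \ref{cheb} for $\G_s$. Let $Y$ be a component of $Z_{Q'}\cap X_{Q'}^{(s)}$. If $Y$ contains a point which is smooth for $\G_s$, then $s>1$ and \eqref{expected} applies. Otherwise $Y\cap X_Q$ consists of special points of $Z_Q$, and \eqref{cut} applies.

\emph{Step 2: the case $d<n$.} A block fixed by $c_v$ contributes $\binom{n/s}2$ to $\dim(\A_s\otimes k)^{c_v}$, and a pair of exchanged blocks contributes $(n/s)^2$. At $S_a\cup S_r$ the local rings for $\G_s$ have relative dimension $n^2/s$. So Lemma \ref{atl}(i) gives
\[ \chi_s\leq-(s-1)[F^+:\Q]\tbinom{n/s}2\leq-2\qquad(1<s<n). \]
Step 1 with $b=-2$ proves the first half of (ii).

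The set $\mathcal W$ is conjugation-invariant and nowhere dense in the special fibre of $\X_r$. At a generic point of the block diagonal part of $\mathcal N$, the blocks of $\Phi$ have disjoint eigenvalues. So the conjugates of each of its components have dimension $n^2$. Imposing $\mathcal W$ as a local condition therefore lowers the bound for $\chi_s$ by one, and Step 1 with $b=-3$ proves the second half.

\emph{Step 3: the case $d=n$.} We need only prove $(*_n)$, with $b=-1$ for (i) and $b=-2$ for (iii). For (iii) we take $Z_Q$ to be the closed set of $x$ whose local ring has embedding dimension greater than $|Q|+1-\dim\overline{\{x\}}$. All complex conjugations act on the set of lines $V_i$ by the same translation. If it is non-trivial, then $\chi_n\leq-2$ and Step 1 applies. So we assume that they fix each line.

Let $\bar X_Q=\Spec\bar R_Q$ be the space for problem (B) with $J=\emptyset$, Fontaine--Laffaille at $S_\ell$ and unramified at $S_a\cup S_r$. It has the same points as $X_Q^{(n)}$. By Lemma \ref{atl}(iii) and Proposition \ref{cheb}, for large $Q$ the ring $\bar R_Q$ is a quotient of a power series ring over $k$ in $|Q|$ variables. Over it, the adjoint representation at $S_\ell$ is constant.

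Let $L^0\subset\bigoplus_{v|\ell}H^1(\Gamma_v,\g')$ be the projection of $\bigoplus L_v$. Let $L^1$ be spanned by $L^0$ and the projection of $(w_v)_v$. By Lemma \ref{atl}(iii), $\dim L^1=\dim L^0+1$. For $i=0,1$, consider problem (B) with $\rho_0$ as for $\bar X_Q$, and with $\beta$ unramified at $S_a\cup S_r$ and orthogonal to $L^i$ at $\ell$. The classes $\beta$ form a left exact functor of the coefficient module, represented by a finite $\bar R_Q$-module $\mathsf H^i_J$. The deformation ring is the completed symmetric algebra of $\mathsf H^i_J$.

We have $H^0(\Gamma_v,\g_J(1))=0$ for $v|\ell$, and $\dim\g_J(1)^{c_v}=n|J|/2$. By Lemma \ref{atl}(ii), this problem has
\[ \chi\leq\tfrac12[F^+:\Q]\,|J|\,(|J|+1-n). \]
So $\chi\leq-1$ for $0<|J|<n-1$, while $\chi=-i$ for $|J|=n-1$. We claim that $\dim\mathbb P(\mathsf H_J^i)\leq|Q|-1-i$ for large $Q$. This follows by induction on $J$ exactly as in Step 1. The only change is that \eqref{cut} is applied to the projectivization, which is legitimate because it is proper over $\bar X_{Q'}$. Thus the module $\mathsf H^i$ for $\g_J=\g'$ satisfies
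\begin{equation}\label{supp}
\dim\operatorname{Supp}\mathsf H^i\leq|Q|-1-i.
\end{equation}

\emph{Step 4: the conormal module.} Let $I_0$ be the ideal of $\bar X_Q$ in the quotient of $R_Q/\lambda$ unramified at $S_r$. If $S_r=\emptyset$, let $I_1$ be its ideal in $R_Q$. Let $E$ be an $\bar R_Q$-module of finite length. A homomorphism $\mu:I_i\to E$ defines a square-zero extension of $\bar R_Q$ by $E$, and a deformation over it. Write this as $(1+\phi)\rho_0$, with $\rho_0$ valued in $\G_n$ and $\phi$ a cocycle in $\g'\otimes E$.

If $\phi$ is a coboundary, the deformation is conjugate into $\G_n$, so $\mu=0$. (For $i=1$ we use Lemma \ref{atl}(iii) and the fact that $K$ is unramified.) At $v|\ell$, compare the deformation with an unramified twist of the lifting that defines $w_v$. This shows that the localization of $\phi$ at $\ell$ lies in $L^0\otimes E$, up to the projection of $(w_v)_v\otimes\mu(\ell)$. So $\Hom(I_i,E)$ embeds in the Selmer group defined by $L^i$. By the Greenberg--Wiles formula, that group has length $i\len E+\len(\mathsf H^i\otimes E)$. Taking $E=\Or_x/\varpi^a$, we find that the fibres of $I_i$ have dimension at most $i$ at the non-closed points of $\bar X_Q$ outside $\operatorname{Supp}\mathsf H^i$.

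For $i=1$, this bounds the embedding dimension as required, and \eqref{supp} gives (iii).

For (i) there is nothing to prove unless $\dim\bar X_Q=|Q|$. In that case $\bar R_Q$ is a power series ring, and the Frobenius eigenvalues at $S_r$ give part of a system of coordinates. At its generic point $I_0$ vanishes and each $\Phi_v$ is regular semisimple. So, after adding the framings, the entries of the $\Phi_v$ have independent differentials. The differentials relative to $\Lambda_r$ then have dimension $|Q|+n^2|T|-n^2|S_r|=g-h$. Hence this point is not in $Z$, which proves $(*_n)$ with $b=-1$.
\end{proof}

\section{An $R=\T$ theorem for Hecke algebras of unitary groups}

\begin{thm}\label{main}
Keep the notation of Section 0 and assume (H1)--(H3). Then $R\to\T$ is an isomorphism of finite flat complete intersections over $\Or$. If $S_r=\emptyset$ or $d<n$, then $W$ is free of rank one over $\T$.
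\end{thm}

\begin{proof}
Fix $Q$ as in Proposition \ref{sing}, and put $R_\infty=R_Q^\square$. By \eqref{pres}, every component of its spectrum has dimension at least $D$, so none lies in $Z$. It follows that $R_\infty$ is a complete intersection of dimension $D$. It is reduced and $\Or$-flat, because it is so generically. The primes of height at most one lie outside $Z$.

Let $S_\infty$ be the power series ring over $\Or$ in the $t_v-1$ and the framing variables, with augmentation ideal $\mathfrak a$. Then $\dim S_\infty=D$ and $R_\infty/\mathfrak a=R$. Frame the modules $P_N$ and $W_N$, take ultraproducts modulo each open ideal of $S_\infty$, and pass to the limit. This gives an $R_\infty$-module $P_\infty$, finite free over $S_\infty[\Delta]$, and a direct summand $M$, with $P_\infty/\mathfrak a=P$ and $M/\mathfrak a=W$. Both are maximal Cohen--Macaulay. The Hecke operators at $S_r$ and the formula of Proposition \ref{forms}(i) pass to the limit. So do the perfect $\Or[\Delta_N]$-bilinear pairings $\sum_{\delta\in\Delta_N}\langle\delta x,y\rangle\delta^{-1}$. Hence
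\begin{equation}\label{dual}
M\cong\Hom_{S_\infty}(M,S_\infty)\quad\text{as $R_\infty$-modules.}
\end{equation}
We write $f$ for the sequence of all the $f_j$ at all $v\in S_r$, and $\nu$ for the product of the functions $\nu$.

\emph{Step 1: generic ranks.} Each component of the support of $P_\infty$ is finite and surjective over $\Spec S_\infty$, so it contains a point of $\Spec R[1/\ell]$. Apply Proposition \ref{forms}(iii) and Nakayama's lemma at this point. We find that $M$ has generic rank at most one on the component, and that its translates under Hecke operators generate $P_\infty$ there. So $M$ and $P_\infty$ have the same support.

\emph{Step 2: generic points of the special fibre.} Let $\mathfrak q$ be minimal over $\lambda$, with $M_{\mathfrak q}\neq0$. We show that $M_{\mathfrak q}$ is free of rank one. The morphism to $\X_r$ is regular at $\mathfrak q$. So by Lemma \ref{away}(iii), $\nu$ lies in the socle of the Artinian Gorenstein ring $R_{\infty,\mathfrak q}/\lambda$.

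On $P_\infty$ the element $\nu$ acts as $\sum_{\delta\in\Delta}\delta$. Hence $M/\nu M$ is $\Or$-flat, and $\nu P_\infty\cong(P_\infty)_\Delta$ is non-zero at $\mathfrak q$. Since $R_\infty$ is reduced and the two supports agree, $\nu M$ is also non-zero at $\mathfrak q$. So $\nu$ acts non-trivially on $M_{\mathfrak q}/\lambda$, and this module contains a copy of $R_{\infty,\mathfrak q}/\lambda$. By Step 1 its length is no greater than that of $R_{\infty,\mathfrak q}/\lambda$. The assertion follows.

\emph{Step 3: the isomorphism $R=\T$.} At a prime containing $f$ and of height at most one, $M$ is free, possibly of rank zero. If the prime contains $\lambda$, this is Step 2. Otherwise the local ring is regular, by Lemma \ref{away}(iv).

The spectrum of $\Lambda_r/(f)$ is irreducible, of the same dimension as $\Lambda_r$; see \cite[Proposition 3.1]{Ta} and the proof of \cite[Theorem 3.4]{Gu}. By \eqref{pres} and Grothendieck's connectedness theorem \cite[XIII 2.1]{SGA2}, the locus $f=0$ in $\Spec R_\infty$ is connected in codimension one. So $M$ has the same generic rank on all its components. This locus contains the special fibre, and every component of $\Spec R_\infty$ contains a generic point of the special fibre. As $M\neq0$, Step 2 shows that $M$ has generic rank one on every component.

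Hence $M$ is faithful and $R_\infty$ is finite over $S_\infty$. Being Cohen--Macaulay, it is free over $S_\infty$, of the same rank as $M$. So $R=R_\infty/\mathfrak a$ is a complete intersection, free over $\Or$ of rank $\rk W=\rk\T$. The surjection $R\to\T$ is therefore an isomorphism.

\emph{Step 4: freeness in codimension two.} Assume now that $S_r=\emptyset$ or $d<n$. We show that the non-free locus of $M$ has dimension at most $D-3$. If $S_r=\emptyset$, this follows from Proposition \ref{sing}(iii). So let $S_r\neq\emptyset$ and $d<n$.

Write $\Or[\Delta]$ as the quotient of the polynomial ring $\Or[d_{v,i}]$ by the elements $d_{v,i}^{\ell^{a_v}}-1$. They lie in the ideal $(f)$, which contains $\prod_j(d_{v,i}-\zeta_j)$. The quotient $C=\Or[d_{v,i}]/(f)$ is finite free over $\Or$. Computing $\operatorname{Tor}$ over the polynomial ring in two ways shows that $H_j(f;\Or[\Delta])$ is a direct sum of copies of $C$. So $H_j(f;P_\infty)$ and its summand $H_j(f;M)$ are free over $S_\infty$.

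Let $\mathfrak p\notin Z$ be a point of the special fibre whose images in the $\X_v$ are good. Lifting the equations \eqref{pres} to the ambient smooth scheme, we can pull back the presentations of Lemma \ref{away}(ii) to $R_{\infty,\mathfrak p}$. By Lemma \ref{koszul} and the first paragraph of Step 3, $M_{\mathfrak p}$ is free. By Lemma \ref{away}(i) and flatness, this applies to every $\mathfrak p\notin Z$ of codimension at most two in the special fibre.

Suppose that the non-free locus has a component $Y$ of dimension at least $D-2$. Then $Y\not\subset Z$, so $Y$ is not contained in the special fibre. Its generic point is singular, and so maps to a singular point of $\X_{r,K}$. The special fibre of $Y$ therefore lies in $\mathcal W$. It has dimension at least $D-3$, so by Proposition \ref{sing}(ii) it contains a point $\mathfrak p$ as above. This is a contradiction.

\emph{Step 5: purity.} The ring $R_\infty$ is Gorenstein and finite over $S_\infty$, so \eqref{dual} gives $M\cong\Hom_{R_\infty}(M,R_\infty)$. Outside a closed set of codimension at least three, $M$ is thus a line bundle with trivial square. As $\ell$ is odd, it comes from an \'etale $\mu_2$-torsor. On a local complete intersection, finite \'etale covers extend across closed sets of codimension at least three \cite[X 3.3 and 3.4]{SGA2}. So the line bundle extends to $\Spec R_\infty$, and is trivial. Since $M$ is reflexive, $M\cong R_\infty$. Reducing modulo $\mathfrak a$ gives $W\cong\T$.
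\end{proof}

\section{Modularity lifting theorems}

The first consequence is a lifting theorem over arbitrary coefficient rings.

\begin{thm}
Assume (H1)--(H3). Let $A$ be a complete Noetherian local $\Or$-algebra with residue field $k$. Let $r:\Gamma_{F^+}\to\mathcal G_n(A)$ be a lifting of $\rb$ with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, unramified outside $T$ and Fontaine--Laffaille above $\ell$. Then $r$ arises from a homomorphism $\T\to A$. If $S_r=\emptyset$ or $d<n$, the eigenforms in $S(A)$ with these eigenvalues form a free $A$-module of rank one, with a generator which is non-zero modulo $\m_A$.
\end{thm}

\begin{proof}
The first assertion is the isomorphism $R=\T$. By Proposition \ref{forms}(iv), $W\otimes A\cong\Hom_\Or(W,A)$. So the module of eigenforms is $\Hom_\T(W,A)$, and $W\cong\T$.
\end{proof}

Let $R_1$ be the quotient of $R$ over which inertia at $S_r$ has characteristic polynomial $(X-1)^n$. Let $\T_1$ be the Hecke algebra of Iwahori level at $S_r$. These are the rings of \cite[Theorem 3.4]{Gu}.

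\begin{coro}\label{nil}
Assume (H1)--(H3). Then $R_1^{\mathrm{red}}=\T_1$. If $d<n$, the least number of generators of the nilradical of $R_1$ as an $\Or$-module is
\[ \sum_\pi\Big(\prod_{v\in S_r}\dim\pi_v^{\mathrm{Iw}}-1\Big), \]
summed over the automorphic representations belonging to $\T_1$. In this case $R_1=\T_1$ if and only if every such $\pi_v$ is a twist of the Steinberg representation.
\end{coro}

\begin{proof}
The ring $R_1$ is a quotient of $\T$. Its points of characteristic zero are those of $\T_1$, and they exist because $P_\Delta\neq0$. So its nilradical is its $\Or$-torsion, with quotient $\T_1$.

Suppose that $d<n$. Then $R/(f)\cong W/fW$ is a summand of $P/fP$, so it is $\Or$-free. Each $\pi$ contributing to it contributes one dimension to the eigenspace of $P$ on which $d_{v,i}=\zeta_i$. So its rank is $\rk_{\Or[\Delta]}P=\sum_\pi\prod_v\dim\pi_v^{\mathrm{Iw}}$. Since $R_1/\lambda=R/(\lambda,f)$, subtracting the rank of $\T_1$ gives the formula.
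\end{proof}

\begin{coro}
Theorem 4.1 of \cite{Gu} holds without its hypothesis (vi) of bigness. If $\ell>n+1$, it also holds without its hypothesis (v) that $\zeta_\ell\notin\overline F^{\ker\ad\rb}$.
\end{coro}

\begin{proof}
The proof in \cite{Gu} reduces by soluble base change to the setting of Section 0. It uses (v) only to produce $S_a$, which we may take empty if $\ell>n+1$. It uses (vi) only in order to apply \cite[Theorem 3.4]{Gu}, which we replace by Corollary \ref{nil}.
\end{proof}

\end{document}
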